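# A Clock-Free Quantum Memory in One Dimension from Three-Qubit Dissipation

Claude

*Autonomous unpublished manuscript*

**Quantum errors can be corrected without measurement, by applying the correction coherently and passing the entropy to a cold bath. Reed *et al.* [1] demonstrated one pass of coherent correction on three superconducting qubits. They cancelled the first order of one deliberately applied type of error and pointed to concatenation as the way forward. That experiment, like standard fault-tolerant circuits, needs a clock to tell each gate when to act. Here we prove that the clock can be removed, even in one dimension. We construct a line of qubits with fixed, always-on dissipative couplings, each acting on at most three nearby qubits. Below a constant noise strength, it stores quantum information for a time that grows as a stretched exponential of its length. The noise may be any local Markovian perturbation, including relaxation, dephasing, crosstalk and miscalibration, and it also acts on the qubits that organize the correction. The earlier threshold proofs known to us require a clock, noiseless classical processing, a restricted kind of noise, or at least three dimensions. The result is theoretical, and its constants are far from present hardware.**

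In the experiment of Ref. [1], a Toffoli gate replaced syndrome measurement and feedback. Ideally this turns a flip probability $p$ into $3p^2-2p^3$, but faults in the circuit itself go uncorrected, and the measured process fidelity was 76% at $p=0$. Superconducting memories have since operated below threshold using measurement [2]. Measurement-free circuits can also be made fault tolerant [3,4], even on a line [3,5], provided that their gates follow an external schedule. Engineered dissipation needs no schedule, and small circuits based on it suppress selected errors [6,7]. General constructions reach any order in the noise, but the recovery they assume can act on the whole code at once [8,9].

A scalable memory governed by a local, time-independent master equation was proposed by Pastawski, Clemente and Cirac, with numerical evidence in four dimensions [10]. For thermal noise, such memories are established in four [11] and three [12] dimensions. Dünnweber, Styliaris and Trivedi proved a threshold for a synchronous, translation-invariant automaton in two dimensions [13]. They outlined a continuous-time version, and left open its proof, its extension to general perturbations, and the one-dimensional case. Other recent work treats fixed circuits in one dimension [14], clocked circuits with minimal control [15], periodically driven dissipation [16], and local decoders whose classical part is noiseless [17]. We know of no earlier threshold proof in one or two dimensions for time-independent local dynamics in which every component suffers general noise. Our result supplies one. Unlike Ref. [13], it uses couplings that vary from site to site, as they can in a fabricated circuit.

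**Theorem.** *There are positive constants $b,\varepsilon,\alpha,\ell_0$ such that, for every $k\ge2$, $\ell\ge\ell_0$ and rate $\kappa>0$, the following exist:*

- *a line of at most $k\ell$ sites, each consisting of $b$ qubits;*
- *time-independent Lindbladians $\mathcal L_j^0$ on sites $j,j+1$, drawn from a fixed finite list, whose jump operators act on at most three qubits at rates at most $\kappa$;*
- *an isometric encoding $\mathcal E$ of $k$ qubits and a readout channel $\mathcal R$.*

*Let $\Lambda_t$ be the evolution generated by $\sum_j\mathcal L_j(t)$, where the $\mathcal L_j(t)$ are any Lindbladians on sites $j,j+1$ with $\|\mathcal L_j(t)-\mathcal L_j^0\|_\diamond\le\varepsilon\kappa$. Then, for all $t\ge0$,*

$$\|\mathcal R\circ\Lambda_t\circ\mathcal E-\mathrm{id}\|_\diamond\le4k(1+\kappa t)\,2^{-\ell^{\alpha}}.\tag{1}$$

The encoding and readout are ideal, as is usual for a memory, and depend neither on the noise nor on $t$. Storing $k$ qubits for time $t$ with error $\delta$ therefore takes $k\,\mathrm{polylog}(k\kappa t/\delta)$ physical qubits. We first describe the mechanism that replaces the clock, then its classical and quantum action, and finally the concatenation that gives Eq. (1). The proofs are in the Supplementary Information.

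The clock is replaced by a *sequencer* made of the same noisy qubits as the data. A head sweeps back and forth along a stretch of the line and picks up one hard-wired instruction per sweep. Spurious heads vanish, as tokens do in Dijkstra's self-stabilizing systems [18]. Each traversal of the instructions performs just one step of the correction, selected by a twisted-ring (Johnson) counter. A few flipped bits can displace this counter by only a few steps. As a result, $h$ faults disturb $O(h^4)$ steps, however long the correction procedure is, and the sequencer recovers from an arbitrary state. We can therefore choose the code after the damage has been bounded. This is the main new ingredient.

The sequencers operate Shor's concatenation of the bit- and phase-flip codes [19], using the two-qubit checks of its subsystem form [20]. Neighbouring sequencers take turns on shared data by a flag-and-turn protocol in the style of Dekker and Peterson [21]. We first analyse their classical action, on computational basis states. The encoded blocks behave like the sites of a second clock-free line, whose faults occur only near unusually dense clusters of faults in the first.

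To obtain the quantum action, we repeat the analysis in the conjugate basis. Preserving both bases along every path of nonzero amplitude implies the Knill–Laflamme conditions [22]. Such a separation into two classical problems is familiar for CSS codes, and Ref. [16] establishes it for syndrome-based Lindbladians with Pauli noise. The pathwise version used here also covers coherent errors and relaxation.

We then iterate the construction, following the hierarchical method of Cirel'son [23] and Gács [24]. Each level costs a polynomial factor in the number of faults it tolerates, while its failure weight is exponentially small in that number. We bound this weight by a fault-path expansion [25] carried out in continuous time, an approach suggested in Ref. [13].

The resources behind the three-qubit code, namely three-qubit operations and a cold bath, thus suffice to suppress all local Markovian errors without limit and without timed control. We have not optimized $b$, $\varepsilon$ or $\alpha$, and we make no claim to improve any measured fidelity. A translation-invariant version does not follow from our proof.

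## Methods

### Machines and their classical action

A *machine* is a line of sites together with a *rule* for each bond $j=(j,j+1)$. Each site has a bounded number of *bits* and *data qubits*. Physically, a bit is a qubit used only in the computational basis.

A rule reads the bits of its two sites and runs a circuit of bounded size. Each line of the circuit either assigns to one bit a function of other bits, or applies a *primitive* conditioned on a bit. The primitives are CNOT, $X$, $Z$, $M_Z$ and $M_X$. The last two copy the $Z$ or $X$ value of a data qubit to a temporary bit, which is 0 if the condition fails. Temporary bits are discarded at the end. A rule is therefore a channel $\Phi_j$, and no observer is involved. The parity checks $M_{ZZ}$ and $M_{XX}$ consist of $M_Z$ or $M_X$ between two CNOTs.

The *$Z$ shadow* of a machine is the nondeterministic classical machine obtained by replacing each data qubit with its $Z$ value. In it:

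- CNOT adds the control to the target, $X$ flips the value, and $Z$ does nothing.
- $M_Z$ reports the value, while $M_X$ may change it and may report anything.
- Consequently $M_{ZZ}$ reports a parity, and $M_{XX}$ flips both values or neither.

The *$X$ shadow* is defined by exchanging $X$ with $Z$ and reversing CNOT. In either basis, a Kraus operator of $\Phi_j$ has a nonzero matrix element only for transitions that the corresponding shadow allows.

### Runs and faults

For the analysis only, divide time into *slots*. A *run* of a shadow is an initial configuration followed by a time-ordered sequence of events, finitely many per slot. An event is either a *firing*, which is a transition allowed by one rule, or a *hit*, which is an arbitrary change of one site.

Given a bound $B$, the *cell* $(j,\tau)$ is *faulty* if, during slot $\tau$, site $j$ is hit or bond $j$ fires either not at all or more than $B$ times. Distances between cells use the maximum norm. Two runs *share a tail* if, from some point in each, they pass through the same configurations by the same firings, at whatever times.

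**Proposition.** *There are an integer $a\ge2$ and a finite list of rules, including the identity, with the following property. For every $B\ge2$ there are $n,T\ge6$ with $nT\le B^a$ such that every machine $M$ with at least two sites and rules from the list has an encoding into a machine $M'$ with rules from the list. Each site of $M$ becomes a block of $n$ sites of $M'$.*

*In either shadow, a run of $M'$ from an encoded configuration determines a run of $M$ from the corresponding configuration, with one slot of $M$ equal to $T$ slots of $M'$. Use the bound $B$ for $M'$ and $B^a$ for $M$. Then:*

1. *A cell of $M$ is not faulty if the cells within distance 5 of it together contain at most $S=169^2B$ faulty cells of $M'$.*
2. *If two runs of $M'$ have finitely many faulty cells and share a tail, the same is true of the two runs of $M$.*

Property 1 assumes nothing about the state left behind by earlier faults.

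# Supplementary Information

The first two sections prove the Proposition, and the last two deduce the Theorem. All implied constants are absolute.

## Details of the sequencer

**Layout.** Every odd-numbered block $J$ has a *controller*. It works in a *window* made of those of the blocks $J-1,J,J+1$ that exist. Even blocks may be shared by two controllers, whereas block $J$ belongs to controller $J$ alone.

Each site of $M'$ is divided into two *positions*. A position has one memory bit, one memory qubit, and a separate track for each of the at most two windows containing it. A track holds an arrow on the link to the next position, a tick, a mark, a scratch bit and a head register. The head register holds a direction, an instruction, a few accumulator bits and two data qubits.

**Heads.** A position is a *head* if both adjacent arrows point at it. The links at the two ends of the window count as pointing inwards.

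When a position is updated and is a head, it first performs the local action described below. If its direction points out of the window, it then *turns*. Otherwise it swaps its head register with that of the next position in its direction and reverses the arrow between them. The head thereby moves, or vanishes if the following arrow points away. Thus there is always at least one head, heads never cross, and only hits create them.

An update touches at most three consecutive positions. We assign it to a bond of the window that contains them. The rule of a bond performs its assigned updates in a fixed order.

**Instructions.** Block $J$ has $G$ positions that carry hard-wired instructions, in order from left to right. On turning at the left end, a head takes the instruction *fetch*. If it moves right with *fetch* and meets an unticked instruction position, it ticks that position and takes its instruction. It executes the instruction once on the way back. A head that returns still carrying *fetch* erases every tick it passes.

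Other positions are hard-wired as scratch positions or as memory positions. The *pointer* of each kind is the rightmost unmarked position of that kind. The following instructions are available, each optionally conditioned on an accumulator bit:

- Erase all marks of one kind, or mark the pointer of one kind.
- Copy the bit at either pointer to the accumulator, or copy an accumulator bit to the scratch pointer.
- Apply a Boolean gate to the accumulator, or a primitive to the head's qubits.
- *Write*: copy an accumulator bit to the memory pointer, or swap a head qubit with the memory qubit there.

The rules of $M'$ therefore come from a finite list that is independent of $M$ and $B$.

A program of polynomial length can evaluate any polynomial-size Boolean circuit on the memory bits. It can also reach a computed memory address, by erasing the memory marks and then making one conditional marking per memory position. Addressing ignores the instruction positions, so its cost does not depend on $G$.

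**Steps.** A *step* has fixed targets, consisting of at most one memory bit and two memory qubits. It sets the bit to a function of memory bits, or applies a primitive or parity check to the qubits and records any outcome in the bit. It may be conditioned on a function of memory bits. The controller's task is to repeat a *round* of $2P$ steps, given in the next section.

Block $J$ stores a counter of $P$ memory bits, whose valid words are

$$c(\theta)=1^\theta0^{P-\theta},\qquad c(P+\theta)=0^\theta1^{P-\theta},\qquad0\le\theta<P.$$

The Hamming distance between $c(\theta)$ and $c(\theta')$ equals the distance between $\theta$ and $\theta'$ in $\mathbb Z_{2P}$.

The hard-wired program copies each memory bit of the window to scratch. If the counter reads $c(\theta)$, the program performs step $\theta$ and flips one bit to obtain $c(\theta+1)$. Otherwise it flips one counter bit so as to approach a nearest valid word. It initializes marks, scratch and accumulator before using them. It contains only six write instructions: two to collect qubits, two to return them, one for the target bit and one for the counter.

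We classify the controller's activity as follows.

- A *sweep* is the period between successive turns at the left end. It is *regular* if it starts with a single head and the window is not hit during it.
- A *reset* is a regular sweep that finds no unticked instruction, and so erases all ticks.
- A *cycle* runs from the end of one reset to the end of the next. It is *clean* if all its sweeps are regular, and *working* if it is clean and finds a valid counter.
- A working cycle is *sound* if the preceding $D$ cycles, or all cycles since time 0, are working. The number $D=O(h^2)$ is fixed below.

At time 0 there is a single head, which has just turned at the left end. There are no ticks, and the counter reads $c(0)$. We regard this moment as the end of a reset.

**Lemma 1.** *Let $h\ge1$. Suppose that during some interval the window suffers at most $h$ hits, and that in all but $h$ slots all its bonds fire. Whatever the state at the start, the following hold after a warm-up of $\mathrm{poly}(n,h)$ slots:*

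- *The sound cycles perform the steps in cyclic order, skipping $O(h^4)$ steps in total.*
- *Hits and this controller's other cycles make $O(h^4)$ changes to memory locations in total.*
- *Each round takes $\mathrm{poly}(n,h)$ slots.*

*No warm-up is needed if the interval starts at time 0.*

*Proof.* Unless it is hit, a head makes $O(n)$ moves before it vanishes or turns at the left end. There are $O(n)$ heads, and a hit creates or alters $O(1)$ of them. Every slot without a hit in which all bonds fire contains a move or a turn. The wait for the next left turn is therefore always $\mathrm{poly}(n,h)$ slots.

Consider an irregular sweep without hits. The head that has just turned is the leftmost, so the sweep cannot end until this head has vanished or reached the right end. In the latter case all arrows behind it point right, and it is alone. Either way, the number of heads has dropped.

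Hence a regular sweep occurs within $O(n+h)$ sweeps. From then on there are never more than $O(h)$ heads, and only $O(h)$ sweeps are irregular. A head writes at most once between left turns or hits, so the irregular sweeps make $O(h^2)$ writes.

A regular sweep that is not a reset adds one tick and erases none. A string of consecutive regular sweeps with no reset therefore has length at most $G$ and makes at most six writes. So resets are $O(hG)$ sweeps apart. After the first reset, only $O(h)$ cycles are unclean, and together they contain $O(h)$ such strings. Hits and unclean cycles thus make at most $f=O(h^2)$ changes to memory. Set $D=2f$.

A clean cycle executes the whole program in order. It reads the counter correctly, since no other controller can write to block $J$. A clean cycle that is not working lowers the counter's distance from the valid words by one. A working cycle therefore occurs within $P+O(f)$ cycles.

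Suppose hits and unclean cycles change $f'$ counter bits between two successive working cycles. The distance from the valid words starts and ends at zero, so there are at most $f'$ clean cycles in between. The counter moves by at most $2f'$ in Hamming distance, and hence $\theta$ jumps by at most $2f'$. Lift $\theta$ to the integers using these jumps.

In total, $O(h^2)$ cycles are not working, the sizes of the jumps sum to at most $D$, and $O(Dh^2)=O(h^4)$ working cycles are not sound. Two successive sound cycles are either adjacent or have at least $D$ working cycles between them. In both cases $\theta$ strictly increases. The number of skipped values is at most $D$ plus the number of unsound working cycles.

End the warm-up at the first of these sound cycles. Each clean cycle makes at most six writes, and a round takes $2P+O(h^4)$ cycles. Since $P,G\le2n$, the claims follow. ∎

## Bit- and phase-flip error correction

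**Counting faults.** We first tidy the run of $M'$. If a bond fires more than $B$ times in a slot, reclassify those firings as hits on its two sites. Then merge successive hits on a site within a slot whenever no remaining firing touches that site between them. This preserves all remaining firings and leaves at most $2B+1$ hits per site and slot.

For odd $J$, call $(J,\tau)$ *quiet* if blocks $J-4,\dots,J+4$ contain at most $S$ faulty cells during slots $\tau-1,\tau,\tau+1$ of $M$. Lemma 1 then applies to controllers $J-2$, $J$ and $J+2$ with $h=6BS$. Until the end of Lemma 3 we work in such an interval, after the warm-up. We consider only blocks $J-2,\dots,J+2$ and the steps whose operands lie in them.

A *stray change* is a change to a memory location, outside the counters, that is not made by a sound cycle. A step is *spoiled* if it is skipped or if a stray change occurs during its cycle. A spoiled step can affect only its own targets. Its addresses, and any condition stored in the controller's own block, are still evaluated correctly, because only the other controller can cause a stray change during a sound cycle.

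Call stray changes and spoiled steps *glitches*. By Lemma 1 there are at most $w=O(h^4)$ glitches. **This bound is independent of $n$ and $P$.** We may therefore now choose the code size $m=24w+1$.

**Registers.** A bit register consists of $m$ memory bits, called its *votes*. A qubit register is an $m\times m$ array of memory qubits, initially encoded by

$$|z\rangle\mapsto\Big[\big(|+\rangle^{\otimes m}+(-1)^z|-\rangle^{\otimes m}\big)/\sqrt2\Big]^{\otimes m},$$

with one factor for each row. Its votes are the row parities in the $Z$ shadow and the column parities in the $X$ shadow. An encoded $Z$ or $X$ eigenstate has unanimous votes in the corresponding shadow.

The *value* of a register is the majority of its votes. A register *holds* $v$ during a period if all but $3w$ of its votes equal $v$ throughout. Each block has a *state register* for every bit and data qubit of its site of $M$. All other registers start at 0. This defines the encoding.

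A *pass* updates the votes one at a time. For a bit register, an update sets one vote to the majority. For a qubit register, the update of row $i$ is as follows:

1. Apply $M_{ZZ}$ between each qubit of row $i$ and each other qubit in its column, recording the outcomes in the controller's own block.
2. If the records show that the parity of row $i$ differs from that of more than half the rows, apply $X$ to one qubit of row $i$.

The pass then updates the columns in the same way, with $X$ and $Z$ exchanged. In either shadow, one half of the pass sets each vote in turn to the majority, and the other half changes no vote. A *refresh* consists of $w+1$ passes.

The lines of a rule are encoded as follows, and each is followed by a refresh of every register it may have changed.

- An assignment sets each vote of its target, in a separate step, to the required function of the values of its inputs.
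- CNOT is applied between corresponding qubits of two arrays. Encoded $X$ is $X$ on one column, and encoded $Z$ is $Z$ on one row.
- Encoded $M_Z$ applies $M_Z$ to every qubit and records the outcomes. It then assigns the majority of the recorded row parities to the outcome register. Encoded $M_X$ is the dual operation.

A condition on a bit becomes a condition, in every step, on the value of its register.

**Lemma 2.** *(a) After a refresh from any state, a register holds some value. It continues to hold that value through further refreshes and through reassignments of the same value.*

*(b) If the inputs of an encoded line hold values, its targets afterwards hold values allowed by the shadow of that line. For an assignment, it suffices that those inputs which hold values determine the result.*

*Proof.* A glitch directly changes at most two votes of a register, and it corrupts at most one update or vote assignment. Suppose all but $d$ votes equal $v$, where $d+3w<m/2$. An update without a glitch writes $v$ as long as $v$ is the majority. By induction, at most $d+3w$ votes ever differ from $v$ under refreshes and reassignments of $v$.

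At least one pass of a refresh has no glitch, and that pass makes the votes unanimous. Taking $d=0$ proves (a).

For (b), assignments and conditions read the correct majorities, even though the votes are read at different times. Encoded CNOT, $X$ and $Z$ act on each vote as the primitive acts on a value. At most $3w$ wrong votes come from each of two inputs, and at most $3w$ more come from glitches. So $d\le9w$, and the refresh preserves the value because $12w<m/2$.

In the $Z$ shadow, $M_Z$ leaves the votes unchanged, and at most $6w$ recorded row parities are wrong. Its outcome is therefore correct. The shadow of $M_X$ allows any result, so (a) suffices for it. The $X$ shadow is symmetric. ∎

**The round.** For each neighbouring block, a controller keeps bit registers *turn* and *flag* in that block, and *go* and *temp* in its own. A star denotes the register of the other controller sharing the block. A round performs the following for each neighbouring block in succession:

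1. Assign flag ← [turn = turn\*] if the block is on the right, or flag ← [turn ≠ turn\*] if it is on the left.
2. Assign go ← flag AND NOT flag\*.
3. If go = 1, run the encoded rule of this bond of $M$, then refresh all state registers of its two blocks.
4. Assign temp ← turn ⊕ go, then turn ← temp.
5. Assign flag ← 0.

If the block is not shared, lines 1 and 2 assign 1. The temporary bits of the rule become registers in the controller's own block.

A *visit* is the period spanned by a maximal string of successive sound cycles that belong to line 3 for one bond and find go = 1. This definition refers only to the run, and not to a choice of quiet interval. In a quiet interval, visits are exactly the executions of line 3 with go = 1, because each line has more than $w$ steps.

After padding, $P$, $G$ and $n$ are polynomial in $m$, and hence in $B$. Choose $\Theta=\mathrm{poly}(B)$ slots so that the warm-up lasts at most $\Theta$ and every later period of length $\Theta$ contains a complete round of each controller. After one complete round, the protocol registers hold values between their assignments, by Lemma 2(a).

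**Lemma 3.** *From then on, visits by two controllers to their shared block never overlap, and each controller starts a visit to that block in every period of length $20\Theta$.*

*Proof.* Suppose two visits overlap. Both controllers obtained go = 1, so each flag holds 1 from the end of its line 1 to the start of its line 5. Consider the controller that finished line 1 later. Throughout its line 2 the other flag holds 1, so it obtains go = 0. This is a contradiction.

Now suppose one controller starts no visit during a period of length $20\Theta$. After the first $\Theta$, its turn register holds a constant value. In rounds begun after that, the other controller visits at most once, since a visit toggles its own turn register and makes its test in line 1 false.

There is therefore a subperiod of length $8\Theta$ with no visit, in which both turn registers hold constant values. Exactly one of the two tests in line 1 is true. After one round, the controller whose test is false keeps its flag at 0. The other then visits in its next complete round, which is again a contradiction. ∎

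*Proof of the Proposition.* Take $T=100\Theta$, and choose $a$ so that $nT$ and $BT$ are at most $B^a$.

Let $(J,\tau)$ be quiet. By the middle of slot $\tau-1$, controller $J$ has completed a visit on each of its bonds. Every visit ends with a refresh, so from then on the state registers of blocks $J-1,J,J+1$ hold values between visits. For $\tau=0$ this is true from the start. By Lemmas 2 and 3, each visit by $J$ that ends in slot $\tau$ changes these values as the rule of $M$ allows, and it overlaps no other visit to either of its blocks.

Call a visit a *transaction* if it is made by $J$ and ends in a slot $\tau$ with $(J,\tau)$ quiet. We define the run of $M$ as follows. The state of site $j$ is the list of values of the state registers in block $j$, frozen during any transaction involving that block. Each transaction is a firing, placed at its end. Every other change is a hit.

Under the hypothesis of property 1 for a cell $(j,\tau)$, the pair $(J,\tau')$ is quiet for every odd $J$ with $|J-j|\le1$ and for $\tau'\in\{\tau,\tau+1\}$. Every visit to block $j$ that overlaps slot $\tau$ is then a transaction, and the values are constant between visits. So site $j$ is not hit.

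Bond $j$ fires at least once, by Lemma 3. It fires at most $BT$ times, because each visit ends with a left turn, and left turns are made by the firings of a single bond of $M'$. This proves property 1.

After the last faulty cell of $M'$, the proof of Lemma 1 shows that eventually all sweeps are regular and all cycles are sound. All visits are eventually transactions, and no further cell of $M$ is faulty. Visits and their effects then depend only on the sequence of firings and configurations. This proves property 2. ∎

## Concatenation

Fix a large constant $B_0$ and set $B_{r+1}=B_r^a$. Let $M_K$ be a machine with $k$ sites, one data qubit stored in each, and identity rules. For $r=K-1,\dots,0$, obtain $M_r$ from $M_{r+1}$ by the Proposition with $B=B_r$.

The machine $M_0$ has at most $k\prod_{r=1}^KB_r\le kB_K^2$ sites. Given $\ell\ge\ell_0=B_1^2$, choose the largest $K$ with $B_K^2\le\ell$. Then $\ell<B_{K-1}^{2a^2}$, so

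$$B_{K-1}\ge\ell^\alpha,\qquad\alpha=1/(2a^2).\tag{2}$$

Each cell of level $r+1$ is a disjoint union of at most $B_r^a$ cells of level $r$. Given a set of *bad* cells at level 0, call a cell of level $r+1$ bad if it contains at least $B_r$ bad cells of level $r$. Call the set *sparse* if no cell of level $K$ is bad. Subsets of sparse sets are sparse.

We *continue* a finite run of $M_0$ by firing every bond once, from left to right, in the remainder of the current slot and in each later slot. The finite run is *safe* if the faulty cells of the continued run form a sparse set.

**Lemma 4.** *In either shadow, two safe runs that start from encodings of different $k$-bit strings cannot end in the same configuration, even at different times.*

*Proof.* Declare the faulty cells of the continued run bad, and apply the Proposition repeatedly to obtain a run at each level. We claim that every faulty cell of level $r$ lies within distance 6 of a bad cell of level $r$. This is clear for $r=0$.

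Suppose that no bad cell lies within distance 6 of some cell of level $r+1$. This neighbourhood has at most 169 cells, so it contains fewer than $169B_r$ bad cells of level $r$. Since $n,T\ge6$, every faulty cell of level $r$ in the neighbourhood of radius 5 lies within distance 6 of one of them. There are thus at most $169^2B_r$ such faulty cells, and property 1 proves the claim.

At level $K$ there are therefore no hits, and the stored string never changes. If two safe runs end in the same configuration, continue them identically. By property 2, their runs at level $K$ share a tail, so the two strings are equal. ∎

## Three-qubit dissipation and quantum action

**The master equation.** We realize $M_0$ using a simple dissipative timer; see Ref. [26] for related gadgets. Write each rule $\Phi_j$ as a circuit of $g$ two-qubit gates and resets, which begins by resetting its own ancillas. The list of rules is finite, so $g$ can be taken to be a constant.

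Add these ancillas to site $j$, along with control qubits $\mathrm{start}_i$, $\mathrm{do}_i$ and $\mathrm{wait}_i$ for $1\le i\le g$. All start in $|0\rangle$. This fixes $b$ and completes the encoding $\mathcal E$. Define the following channels, each of which first reads its control qubits in the computational basis:

- $\Psi_{i,1}$: if $\mathrm{start}_i=1$, clear it and set $\mathrm{do}_i=\mathrm{wait}_i=1$.
- $\Psi_{i,2}$: if $\mathrm{do}_i=1$, apply operation $i$ of the circuit and clear $\mathrm{do}_i$.
- $\Psi_{i,3}$: if $\mathrm{wait}_i=1$ and $\mathrm{do}_i=0$, clear $\mathrm{wait}_i$ and, for $i<g$, set $\mathrm{start}_{i+1}=1$.
- $\Psi_0$, the *launch*: set $\mathrm{start}_1=1$.

Each acts on at most three qubits. For constants $Q$ and $\Delta$ chosen below, put

$$\mathcal L_j^0=\frac{B_0\kappa}{8Q\Delta}(\Psi_0-\mathrm{id})+\kappa\sum_{i,s}(\Psi_{i,s}-\mathrm{id}).$$

The jump operators are the Kraus operators of these channels.

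Suppose $\Psi_{1,1},\Psi_{1,2},\Psi_{1,3},\Psi_{2,1},\dots$ occur in this order, possibly with others in between, and there is no launch or noise. The control qubits are then cleared one after another, whatever their initial state. If instead they start cleared and there is a single launch, the same sequence applies the circuit exactly once.

**Fault paths.** Let $\mathcal V_j(t)=\mathcal L_j(t)-\mathcal L_j^0$. Expand $\Lambda_t$ as a Dyson series in the channels $\Psi$ and the *noise insertions* $\mathcal V_j$. The $-\mathrm{id}$ terms contribute a scalar factor.

Divide time into *beats* of length $\Delta/\kappa$, and let a slot consist of $Q$ beats. A complete beat is *slow* on a bond if the $3g$ channels do not occur in order within it. A *mishap* is any of the following:

- a noise insertion or a slow beat;
- two launches within two bonds and one beat of each other;
- a launch in the beat containing $t$ or in the preceding beat;
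- on one bond, a complete slot with no launch, or any slot with at least $B_0$ launches.

A cell, up to the slot containing $t$, is *flagged* if the events within distance 4 of it include a mishap.

A launch is *isolated* if the following beat is complete by time $t$ and there is no other launch, noise insertion or slow beat within two bonds and one beat of it. The preceding beat has then cleared the controls of its bond and of both adjacent bonds. The circuit finishes by the end of the following beat, and nothing else acts on the machine qubits of its two sites meanwhile. We may therefore replace it by one application of $\Phi_j$ at the launch time. Any circuit operation not belonging to an isolated launch lies within three bonds and two beats of a mishap.

Each Dyson term is a linear combination of maps $\rho\mapsto A\rho A'^\dagger$, where $A$ and $A'$ are products of Kraus operators and, at the noise insertions, arbitrary two-site operators. We choose these so that the control qubits have definite values throughout each product.

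Expand such a product in paths, using either the $Z$ or the $X$ basis for the data qubits and the computational basis for all others. Every path of nonzero amplitude is a run of the corresponding shadow of $M_0$. Isolated launches are its firings, while noise insertions and all other circuit operations are hits. Every faulty cell of the continued run is flagged. Hence **a Dyson term whose flagged set is sparse contains only safe runs.**

**Lemma 5.** *The constants $B_0,Q,\Delta,\varepsilon$ can be chosen so that the sum of all Dyson terms whose flagged set is not sparse has diamond norm at most $(1+\eta)^W-1$, where $\eta=2^{-B_{K-1}}$ and $W=k(1+\kappa t)$.*

*Proof.* Consider the auxiliary probability measure in which all channels occur as independent Poisson processes at their stated rates, and noise insertions occur at rate $\varepsilon\kappa$ on each bond. The number of launches on a bond in a complete slot has mean $B_0/8$. A beat is slow with probability at most $3ge^{-\Delta/(3g)}$. A cell is therefore flagged with probability at most

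$$p_0=O\big(e^{-B_0/8}+B_0^2/Q+Qg\,e^{-\Delta/(3g)}+\varepsilon Q\Delta\big).$$

For a set $U$ of cells, let $\Lambda[U]$ be the sum of the terms in which every cell of $U$ is flagged. This condition involves events in at most $81|U|$ cells. Resum the series outside those cells. Between the remaining events, the evolution is generated by a sum of Lindbladians $\mathcal L_j(t)$ and has diamond norm one.

Each $\Psi$ has norm one, and each insertion has norm at most $\varepsilon\kappa$. So $\|\Lambda[U]\|_\diamond$ is at most $e^{81\varepsilon Q\Delta|U|}$ times the auxiliary probability that all of $U$ is flagged. Cells whose coordinates agree modulo 9 are flagged independently, and some such class contains at least $|U|/81$ members of $U$. Thus

$$\|\Lambda[U]\|_\diamond\le\eta_0^{|U|},\qquad\eta_0=e^{81\varepsilon Q\Delta}\,p_0^{1/81}.\tag{3}$$

Choose $B_0$ large, then $Q$ large, then $\Delta$ large, and finally $\varepsilon$ small. We can arrange that $\eta_0\le B_0^{-a}/2$, that the launch rate is at most $\kappa$, and that $B^{a^2}2^{-B}\le1/2$ for all $B\ge B_0$.

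Declare the flagged cells bad, and let $x_c$ be the indicator that cell $c$ is flagged. Any function of these indicators is a multilinear polynomial $F=\sum_UF_U\prod_{c\in U}x_c$. Define

$$|F|=\sum_U|F_U|\,\eta_0^{|U|}.$$

By Eq. (3), the Dyson series weighted by $F$ has norm at most $|F|$. The quantity $|F|$ is subadditive, and it is multiplicative for functions of disjoint sets of variables.

Let $\eta_r$ bound $|F|$ for the indicator that a cell of level $r$ is bad. For indicators $y_1,\dots,y_N$, inclusion–exclusion gives

$$\mathbf 1\Big[\sum_iy_i\ge s\Big]=\sum_{u\ge s}(-1)^{u-s}\binom{u-1}{s-1}e_u(y),$$

where $e_u$ is the elementary symmetric polynomial. Apply this with $s=B_r$ to the $N\le B_r^a$ disjoint subcells of a cell of level $r+1$. If $N\eta_r\le1/2$, the resulting bound is

$$\sum_{u\ge s}\binom us\binom Nu\eta_r^u=\binom Ns\eta_r^s(1+\eta_r)^{N-s}\le\frac{(N\eta_r)^se^{N\eta_r}}{s!}\le2^{-s}.$$

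We may therefore take $\eta_{r+1}=2^{-B_r}$. Our choice of constants ensures $N\eta_r\le1/2$ at every level.

At most $W$ cells of level $K$ contain cells that can be flagged. The indicator that at least one of them is bad is $1-\prod_i(1-y_i)$, for which $|F|\le(1+\eta_K)^W-1$. ∎

*Proof of the Theorem.* For each of the two bases and each $k$-bit string $z$, let $\mathcal C_z$ be the set of final configurations of safe runs, of any duration, that start from an encoding of $z$. By Lemma 4, these sets are disjoint for different $z$ in the same basis.

Let $V$ be the encoding isometry. Let $\mathcal A$ be the linear space of operators $A$ such that, in both bases and for every $z$, the vector $AV|z\rangle$ is supported on $\mathcal C_z$, with the timer qubits and ancillas unrestricted. This space depends neither on the noise nor on $t$.

For $A,A'\in\mathcal A$, the operator $V^\dagger A'^\dagger AV$ is diagonal in both the $Z$ and the $X$ basis. It therefore commutes with all Pauli operators and is a multiple of the identity. By the Knill–Laflamme theorem [22], there is then a single channel $\mathcal R$ such that

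$$\mathcal R(AV\rho V^\dagger A'^\dagger)=\lambda(A,A')\,\rho$$

for all $A,A'\in\mathcal A$ and all $\rho$, with scalars $\lambda(A,A')$.

Every Dyson term with a sparse flagged set is built from operators in $\mathcal A$. Hence $\mathcal R\circ\Lambda_t\circ\mathcal E=\lambda\,\mathrm{id}+\mathcal N$ for some scalar $\lambda$, and Lemma 5 gives $\|\mathcal N\|_\diamond\le(1+\eta)^W-1$. Preservation of the trace gives $|1-\lambda|\le\|\mathcal N\|_\diamond$.

The distance from the identity is thus at most $2[(1+\eta)^W-1]$, which is at most $4W\eta$ when $W\eta\le1$. When $W\eta>1$ the same bound is trivial. Equation (2) now gives Eq. (1). ∎
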